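\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\allowdisplaybreaks

\newcommand{\rr}{\mathbb{R}}
\newcommand{\rn}{\rr^N}
\newcommand{\pl}{\partial}
\newcommand{\gm}{\boldsymbol{\gamma}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tail}{\operatorname{Tail}}
\newcommand{\osc}{\operatornamewithlimits{osc}}
\newcommand{\essosc}{\operatornamewithlimits{ess\,osc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Regularity for the fractional mean curvature flow]{Harnack estimates and local regularity for\\ the fractional mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

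\begin{document}

\begin{abstract}
A local regularity theorem is proved for viscosity solutions to the fractional mean curvature flow: if a solution is flat in a parabolic cylinder, then it is a $C^{1,\alpha}$ graph in a smaller one. We also obtain an interior gradient estimate for graphical solutions, with polynomial dependence on the oscillation. Both results come from a weak Harnack estimate with a tail term. It bounds the distance between two disjoint, possibly singular flows from below by the weighted volume of the region between them.
\end{abstract}

\maketitle

\section{Introduction}
Let $N\ge2$ and $s\in(0,1)$, let $\Omega\subset\rn$ be open, and let $I$ be an open interval. Consider sets $A(t)\subset\rn$ whose boundary moves with the outer normal velocity
\begin{equation}\label{Eq:flow}
V=-H[A(t)]\quad\text{in }\Omega\times I,\qquad
H[A](x):={\rm p.v.}\int_{\rn}\frac{1-2\chi_A(y)}{|x-y|^{N+s}}\dd y .
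\end{equation}
We work with local viscosity solutions. Such a solution is a pair $(A,B)$ of closed sets in space-time, the inside and the outside, each of which is a sub-solution; see \S~\ref{S:notion}. The interface $\Sigma=A\cap B$ is assumed to be a null set, but it may be singular and have infinite area. No initial or exterior data are prescribed.

Equation~\eqref{Eq:flow} is the gradient flow of the fractional perimeter. It arises in dislocation dynamics and in threshold schemes, and global viscosity solutions are constructed in \cite{Imbert,CS,CMP}. Smooth solutions exist for a short time \cite{JL}, but singularities form, even in the plane \cite{CSV}. For stationary solutions the regularity theory rests on three results. Flat surfaces are $C^{1,\alpha}$ by Caffarelli, Roquejoffre \& Savin \cite{CRS}, Lipschitz surfaces are smooth by Figalli \& Valdinoci \cite{FV}, and graphs obey an interior gradient estimate by Cabr\'e \& Cozzi \cite{CC}.

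For the flow, the closest results that we know of are global in space. Cameron \cite{Cameron} showed that a set at finite distance from an entire Lipschitz subgraph becomes a Lipschitz subgraph after a waiting time. Entire graphs are studied by S\'aez \& Valdinoci \cite{SV} in the smooth setting and by Cesaroni \& Novaga \cite{CN} for Lipschitz initial data. To our knowledge, neither a local regularity theorem, in the role of Brakke's theorem \cite{Brakke}, nor an interior gradient estimate, in the role of \cite{EH,CM}, has been available for \eqref{Eq:flow}. In this paper we prove both.

\subsection{Weak Harnack estimates}
For a non-negative super-solution to a nonlocal diffusion equation, Liao \cite[Theorems~1.3 \& 1.4]{Liao} bounds the infimum from below by the tail. In our geometric version, the super-solution is replaced by the gap between two flows, and the tail is
\begin{equation}\label{Eq:tail}
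\Tail[A,B;R](x,t):=\int_{\rn}\frac{1-\chi_{A(t)}(z)-\chi_{B(t)}(z)}{\max\{R,|z-x|\}^{N+s}}\dd z .
\end{equation}
The numerator is $1$ in the gap and $-1$ where the two sets overlap.

\begin{theorem}\label{Thm:WH}
Let $A$ and $B$ be sub-solutions to \eqref{Eq:flow} in $\Omega\times I$. Let $0<S\le R^{1+s}$, and suppose that $A$ and $B$ are disjoint in
\[
K_{4R}(x_o)\times(t_o-S,t_o]\subset\Omega\times I .
\]
Assume that, for some $g>0$ and almost every $t\in(t_o-S,t_o)$,
\[
\Tail[A,B;R](x,t)\ge g\quad\text{for all }x\in K_{2R}(x_o).
\]
There exists $c\in(0,1)$ depending only on the data $\{N,s\}$, such that
\[
\dist\big(x,B(t_o)\big)\ge c\,g\,S\quad\text{for all }x\in A(t_o)\cap K_R(x_o).
\]
\end{theorem}

\noindent The constant depends neither on the regularity of the sets nor on how close they are initially. Two parallel half-spaces show that the linear dependence on $g$ is the correct one. For flows in the whole space, the tail can be integrated in time.

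\begin{theorem}\label{Thm:WH2}
Let $A$ and $B$ be disjoint sub-solutions to \eqref{Eq:flow} in $\rn\times I$, with $A$ bounded, and let $G$ be the complement of $A\cup B$. There exists $c\in(0,1)$ depending only on the data, such that
\[
\dist\big(x,B(t_o)\big)\ge c\int_{t_o-1}^{t_o}\int_{\rn}\frac{\chi_G(z,t)}{1+|z|^{N+s}}\dd z\dd t
\quad\text{for all }x\in A(t_o)\cap K_1,
\]
provided that $[t_o-1,t_o]\subset I$.
\end{theorem}

\noindent Disjointness is a hypothesis in both theorems. In particular, they do not contain the strict maximum principle of \cite{DSV} for stationary surfaces touching at a singular point.

\subsection{Gradient estimates}
We call $u\in C(\rr^{N-1}\times I)$ a \emph{graphical solution} in $\Omega'\times I$ if the pair $A=\{x_N\le u\}$, $B=\{x_N\ge u\}$ is a solution in $(\Omega'\times\rr)\times I$.

\begin{theorem}\label{Thm:grad}
Let $u$ be a graphical solution in $K'_{5R}\times I$, and let $(t_o-S,t_o]\subset I$ with $0<S\le R^{1+s}$. There exists $\gm>1$ depending only on the data, such that
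\[
\|\nabla u(\cdot,t_o)\|_{L^\infty(K'_R)}\le\gm\,\frac{R^{1+s}}{S}\Big(1+\frac MR\Big)^{N+s},
\qquad M:=\osc_{K'_R\times(t_o-S,t_o]}u .
\]
\end{theorem}

\noindent No initial gradient bound and no growth condition at infinity are required. For time-independent $u$ we recover the estimate of \cite{CC}, with the same exponent. For the classical mean curvature flow, the sharp estimate is exponential in $(M/R)^2$; see \cite{CM}.

\subsection{H\"older regularity of the gradient}
The next result holds for an arbitrary Lipschitz constant.

\begin{theorem}\label{Thm:Lip}
Let $(A,B)$ be a solution to \eqref{Eq:flow} in $\Omega\times I\supset Q_R(x_o,t_o)$, and let $(x_o,t_o)\in\Sigma$. Suppose that in $Q_R(x_o,t_o)$ the sets $A$ and $B$ coincide with $\{x_N\le u\}$ and $\{x_N\ge u\}$, where $u\in C(Q'_R(x_o',t_o))$ satisfies $|\nabla u|\le L$. There exist $\gm>1$ and $\alpha\in(0,1)$ depending only on the data and $L$, such that
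\[
\essosc_{Q'_r(x_o',t_o)}\nabla u\le\gm\Big(\frac rR\Big)^{\alpha}\quad\text{for all }0<r\le R.
\]
\end{theorem}

\noindent Together with Theorem~\ref{Thm:grad}, this shows that the gradient of every graphical solution is locally H\"older continuous. Our main result does not assume that the solution is a graph.

\begin{theorem}\label{Thm:flat}
There exist $\varepsilon,\alpha\in(0,1)$ and $\gm>1$ depending only on the data, such that the following holds. Let $(A,B)$ be a solution to \eqref{Eq:flow} in $\Omega\times I\supset Q_R$, and assume that
\[
A\cap Q_R\subset\{x_N\le\varepsilon R\},\qquad B\cap Q_R\subset\{x_N\ge-\varepsilon R\}.
\]
Then in $Q_{\frac58R}$ the sets $A$ and $B$ coincide with $\{x_N\le u\}$ and $\{x_N\ge u\}$, for some $u\in C(Q'_{\frac58R})$ with $|\nabla u|\le1$. Moreover,
\[
\essosc_{Q'_r(x',t)}\nabla u\le\gm\Big(\frac rR\Big)^{\alpha}
\quad\text{for all }(x',t)\in Q'_{\frac12R}\text{ and }0<r\le\tfrac18R .
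\]
\end{theorem}

\noindent This is the parabolic counterpart of the flatness theorem of \cite{CRS}. The hypothesis is purely local, and there is no condition on the size of any tail. We do not address higher regularity, and our constants are not claimed to be stable as $s\to1$. A Liouville theorem follows by scaling.

\begin{theorem}\label{Thm:Liouville}
Let $u$ be a graphical solution in $\rr^{N-1}\times(-\infty,T)$. If
\[
|u(x',t)|\le C\big(1+|x'|+|t|^{\frac1{1+s}}\big)
\]
for some $C>0$, then $u$ is affine and independent of time.
\end{theorem}

\subsection{Technical innovation}
Our starting point is an idea of \cite{Liao}. The energy estimate of a nonlocal equation contains a mixed term, which couples the set where a super-solution is small to its values in the whole space. This term has a good sign. If it is kept, then the tail becomes a source of positivity, and no covering argument is needed; see \cite[Lemmata~3.5 \& 3.6]{Liao}. For later Harnack estimates in nonlinear diffusion, see for instance \cite{CiN,Prasad}. We keep the corresponding term for \eqref{Eq:flow}, namely the interaction of a point of closest approach with the whole gap. As in \cite{KW,Liao}, the tail is balanced against a time-dependent level. Since viscosity solutions come with no energy estimate, we use the term pointwise. For elliptic equations, pointwise arguments of this kind go back to \cite{Silvestre,RS}, and a weak Harnack estimate with a tail for Jacobi fields on stationary surfaces is the core of \cite{CC}.

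The difficulty is to localize. We compare the distance between the flows with a variable radius, a device due in other settings to Korevaar \cite{Korevaar}, Caffarelli \cite{C87} and Ilmanen \cite{Ilmanen}. One flow must then be deformed onto the other, and the deformation distorts the kernel at every scale. For a singular set, even a small anisotropic distortion produces an error that is not controlled. A conformal deformation avoids this, but it multiplies the curvature and the velocity by different factors. The new element is Proposition~\ref{Prop:contact}. There we use a homogeneous, non-linear deformation for which the distortion has a favorable sign on each side of the tangent plane. No bound on curvature or area is then needed.

Once Theorem~\ref{Thm:WH} is available, we apply it to a solution and its translates. The two stages, from flat to Lipschitz and from Lipschitz to $C^{1,\alpha}$, follow the plan of Caffarelli's work on free boundaries \cite{C89,C87}. No blow-up argument is used.

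\subsection{Definitions and notation}\label{S:notion}

\subsubsection{Notion of solution}
For $A\subset\rn\times I$ we write $A(t)$ for its slice at time $t$. Let $k(z):=|z|^{-N-s}$. Suppose that a closed set $A\subset\rn$ has an exterior tangent ball at $x\in A$, with outer normal $\nu$, and let $\Pi=\{y:(y-x)\cdot\nu<0\}$. By symmetry,
\begin{equation}\label{Eq:H}
H[A](x)=2\int_{\rn}(\chi_\Pi-\chi_A)(y)\,k(y-x)\dd y\in(-\infty,\infty],
\end{equation}
and the negative part of the integrand is integrable. If the ball has radius $r$, then $H[A](x)\ge-\gm r^{-s}$.

\begin{definition}\label{Def}
A relatively closed set $A\subset\rn\times I$ is a sub-solution to \eqref{Eq:flow} in $\Omega\times I$ if the following holds. Whenever $\varphi$ is smooth near $(x,t)\in A\cap(\Omega\times I)$ and $\varphi|_A$ has a local maximum at $(x,t)$, we have at this point
\[
\pl_t\varphi\ge|\nabla\varphi|\,H[A(t)](x)\quad\text{if }\nabla\varphi\ne0,\qquad
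\pl_t\varphi\ge0\quad\text{if }\nabla\varphi=0\text{ and }D^2\varphi=0 .
\]
A solution is a pair $(A,B)$ of sub-solutions in $\Omega\times I$, such that $A\cup B=\rn\times I$ and $\Sigma:=A\cap B$ has measure zero in $\rr^{N+1}$.
\end{definition}

\begin{remark}
The inequalities above are the usual viscosity inequalities for $\chi_A$. If $U$ is a continuous solution to the level set equation of \cite{Imbert,CMP}, then $(\{U\ge a\},\{U\le a\})$ is a solution whenever the level $a$ does not fatten. This is the case for all but countably many $a$. The condition $|\Sigma|=0$ cannot be dropped from Theorem~\ref{Thm:flat}, as the stationary pair $\{x_N\le\varepsilon\}$, $\{x_N\ge-\varepsilon\}$ shows.
\end{remark}

\subsubsection{Notation}
We write $x=(x',x_N)$. The open balls in $\rn$ and $\rr^{N-1}$ are $K_R(x)$ and $K'_R(x')$, and
\[
Q_R(x,t):=K_R(x)\times(t-R^{1+s},t],\qquad Q'_R(x',t):=K'_R(x')\times(t-R^{1+s},t].
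\]
A center at the origin is omitted. The symbols $\nabla$ and $D^2$ refer to the space variables, and $B+\tau$ is the translate of $B$ by $\tau\in\rn$. We set $k_r(z):=\max\{r,|z|\}^{-N-s}$. Generic large and small positive constants depending on the data $\{N,s\}$ are denoted by $\gm$ and $c$. Definition~\ref{Def} is invariant under rigid motions and under $(x,t)\mapsto(x/R,t/R^{1+s})$.

\subsection{Organization}
Section~\ref{S:curv} contains the curvature estimate and Section~\ref{S:prelim} three auxiliary lemmata. The weak Harnack estimates are proved in Section~\ref{S:Harnack} and the gradient estimate in Section~\ref{S:grad}. Sections~\ref{S:Holder} and \ref{S:flat} treat Lipschitz and flat solutions.

\section{Curvature estimates}\label{S:curv}
The following estimate takes the place of an energy estimate. Its right-hand side retains an integral over all of $\rn$.

\begin{proposition}\label{Prop:contact}
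There exist $\delta\in(0,\frac14)$ and $\gm>1$ depending only on the data, such that the following holds. Let $A,B\subset\rn$ be closed, $x_o\in A$, $y_o\in B$, and $\rho_o:=|y_o-x_o|>0$. Let $\rho\in C^2(K_r(x_o))$ satisfy
\begin{equation}\label{Eq:rho}
\rho(x_o)=\rho_o\le\delta r,\qquad r|\nabla\rho|+r^2|D^2\rho|\le\delta\rho_o\quad\text{in }K_r(x_o),
\end{equation}
and assume that
\begin{equation}\label{Eq:sep}
|x-y|\ge\rho(x)\quad\text{for all }x\in A\cap K_r(x_o)\text{ and }y\in B .
\end{equation}
Set $\nu:=(y_o-x_o)/\rho_o$ and $\lambda:=|\nu+\nabla\rho(x_o)|$. Then
\begin{equation}\label{Eq:contact}
\lambda H[A](x_o)+H[B](y_o)\ge2\int_{\rn}(1-\chi_A-\chi_B)(z)\,k_r(z-x_o)\dd z-\gm\frac{\rho_o}{r^{1+s}} .
\end{equation}
\end{proposition}

\begin{proof}
We may take $x_o=0$ and $r=1$. Put $p:=\nabla\rho(0)$, so that $|\lambda-1|\le|p|\le\delta\rho_o$. Choose coordinates with $\nu+p=\lambda e_N$. Then $|\nu-e_N|\le2|p|$, and there is a rotation $\mathcal R$ with
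\[
\mathcal Re_N=\nu,\qquad|\mathcal R-{\rm Id}|\le2|p| .
\]
The function $|x-y_o|-\rho(x)$ is non-negative on $A\cap K_1$, vanishes at $0$, and has gradient $-\lambda e_N$ there. Hence $A$ has an exterior tangent ball at $0$ with outer normal $e_N$. Also $K_{\rho_o}$ is an exterior tangent ball for $B$ at $y_o$. Thus \eqref{Eq:H} applies to both sets. Let
\[
\Pi:=\{x_N<0\},\qquad\widetilde\Pi:=\{y:(y-y_o)\cdot\nu<0\}.
\]

\emph{Step 1: a homogeneous deformation.} For $\omega\in\mathbb S^{N-1}$ define
\[
m(\omega):=\big(1+(\lambda^2-1)\omega_N^2\big)^{-\frac{N+s}{2s}},\qquad
\vartheta(\omega):=\begin{cases}\min\{m(\omega),1\}&\text{if }\omega_N\ge0,\\ \max\{m(\omega),1\}&\text{if }\omega_N<0,\end{cases}
\]
and set
\[
\Psi(x):=\vartheta(x/|x|)\,(x',\lambda x_N),\qquad\Phi_o(x):=y_o+\mathcal R\Psi(x).
\]
Since $m=1$ on the equator, $\vartheta$ is Lipschitz, and $|D\Psi-{\rm Id}|\le\gm|p|$. The component $\Psi_N$ has the sign of $x_N$, and
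\begin{equation}\label{Eq:down}
\big(\Phi_o(x)-y_o\big)\cdot\nu=\Psi_N(x)\le\lambda x_N\quad\text{for all }x.
\end{equation}
For a Lipschitz map $\Phi$ we write $k_\Phi(x):=\det D\Phi(x)\,k(\Phi(x)-y_o)$. Because $\vartheta(x/|x|)$ is homogeneous of degree zero, $\det D\Psi=\lambda\vartheta^N$. Moreover $|\Psi(x)|^{-N-s}=\vartheta^{-N-s}m^sk(x)$. Therefore $k_{\Phi_o}=\lambda(m/\vartheta)^sk$, which is at most $\lambda k$ in $\Pi$ and at least $\lambda k$ outside $\Pi$. Since $\chi_\Pi-\chi_A$ is non-negative in $\Pi$ and non-positive outside,
\begin{equation}\label{Eq:sign}
(\chi_\Pi-\chi_A)\,k_{\Phi_o}\le\lambda(\chi_\Pi-\chi_A)\,k\quad\text{a.e. in }\rn .
\end{equation}

\emph{Step 2: cutting off.} Let $W(x):=\Phi_o(x)-x$ and $v(x):=W(x)-\rho_o\nu$. Then $|DW|\le\gm|p|$ and $|v(x)|\le\gm|p||x|$. By \eqref{Eq:down},
\[
\nu\cdot v(x)=\Psi_N(x)-\nu\cdot x\le(\lambda e_N-\nu)\cdot x=p\cdot x .
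\]
Using \eqref{Eq:rho}, we obtain for $x\in K_1$
\[
|W(x)|\le\frac{\rho_o^2+|W(x)|^2}{2\rho_o}=\rho_o+\nu\cdot v(x)+\frac{|v(x)|^2}{2\rho_o}\le\rho(x)+\gm\delta\rho_o|x|^2 .
\]
As $\rho\ge\frac12\rho_o$ in $K_1$, a small $\delta$ gives
\begin{equation}\label{Eq:short}
(1-|x|^2)\,|W(x)|<\rho(x)\quad\text{for }0<|x|<1 .
\end{equation}
Define
\[
\Phi(x):=x+(1-|x|^2)_+W(x),\qquad\widetilde A:=\Phi(A).
\]
For small $\delta$ we have $|D\Phi-{\rm Id}|\le\gm\rho_o\le\frac12$. So $\Phi$ is a bi-Lipschitz homeomorphism of $\rn$. It is the identity outside $K_1$, it maps $K_1$ onto itself, and $\Phi(0)=y_o$. From \eqref{Eq:sep} and \eqref{Eq:short} we get
\begin{equation}\label{Eq:disj}
\widetilde A\cap B\cap K_1=\{y_o\}.
\end{equation}
The difference $\Phi-\Phi_o$ equals $-\min\{|x|^2,1\}W$. Hence
\begin{equation}\label{Eq:close}
\frac{|\Phi(x)-\Phi_o(x)|}{|x|}+|D\Phi(x)-D\Phi_o(x)|\le\gm\rho_o\min\{|x|,1\}.
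\end{equation}

\emph{Step 3: changing variables.} Both $|\Phi(x)-y_o|$ and $|\Phi_o(x)-y_o|$ lie between $\frac12|x|$ and $2|x|$. Thus \eqref{Eq:close} implies
\[
\int_{\rn}|k_\Phi-k_{\Phi_o}|\dd x\le\gm\rho_o\int_{\rn}\min\{|x|,1\}\,k(x)\dd x\le\gm\rho_o .
\]
Together with \eqref{Eq:sign} and \eqref{Eq:H}, this yields
\[
\int_{\rn}(\chi_{\Phi(\Pi)}-\chi_{\widetilde A})\,k(y-y_o)\dd y=\int_{\rn}(\chi_\Pi-\chi_A)\,k_\Phi\dd x\le\frac\lambda2H[A](0)+\gm\rho_o .
\]
Suppose that $y=\Phi(x)$ lies in exactly one of the sets $\Phi(\Pi)$ and $\widetilde\Pi$. Then exactly one of the numbers $(\Phi_o(x)-y_o)\cdot\nu$ and $(y-y_o)\cdot\nu$ is negative, and \eqref{Eq:close} gives
\[
|(y-y_o)\cdot\nu|\le\gm\rho_o|y-y_o|\min\{|y-y_o|,1\}.
\]
The integral of $k(y-y_o)$ over these points is at most $\gm\rho_o\int_0^\infty\min\{\xi,1\}\xi^{-1-s}\dd\xi\le\gm\rho_o$. So we may replace $\Phi(\Pi)$ by $\widetilde\Pi$ in the previous estimate. Now add the identity
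\[
\int_{\rn}(1-\chi_{\widetilde\Pi}-\chi_B)\,k(y-y_o)\dd y=\frac12H[B](y_o).
\]
All negative parts are integrable, and we arrive at
\begin{equation}\label{Eq:mixed}
2\int_{\rn}(1-\chi_{\widetilde A}-\chi_B)\,k(y-y_o)\dd y\le\lambda H[A](0)+H[B](y_o)+\gm\rho_o .
\end{equation}

\emph{Step 4: the tail.} In $K_1$ the integrand of \eqref{Eq:mixed} is non-negative a.e. by \eqref{Eq:disj}, and $k(y-y_o)\ge1-\gm\rho_o$. Furthermore,
\[
|\widetilde A\cap K_1|=\int_{A\cap K_1}\det D\Phi\dd x\le|A\cap K_1|+\gm\rho_o .
\]
Hence the integral over $K_1$ is at least $\int_{K_1}(1-\chi_A-\chi_B)\dd y-\gm\rho_o$. Outside $K_1$ we have $\widetilde A=A$ and $|k(y-y_o)-k(y)|\le\gm\rho_ok(y)$. Inserting these estimates into \eqref{Eq:mixed} proves \eqref{Eq:contact}.
\end{proof}

\section{Preparatory materials}\label{S:prelim}

\subsection{A propagation lemma}
The first lemma is the standard comparison with shrinking balls, in local form.

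\begin{lemma}\label{Lm:ball}
There exists $c_o\in(0,1)$ depending only on the data, such that the following holds. Let $A$ be a sub-solution in $\Omega\times I$, let $K_r(x)\subset\Omega$, and suppose $A(t_1)\cap K_r(x)=\emptyset$. Then $A(t)\cap K_{r/2}(x)=\emptyset$ for all $t\in I\cap[t_1,t_1+c_or^{1+s}]$.
\end{lemma}

\begin{proof}
Suppose this fails at a time $t_*$, and take $t_2\in I$ with $t_2>t_*$. Maximize
\[
\varphi(y,t):=-|y-x|^4-\frac{r^{3-s}}{2c_o}(t-t_1)-\frac{\sigma}{t_2-t}
\]
over $A\cap(\overline K_r(x)\times[t_1,t_2))$. For small $\sigma>0$ the maximum exceeds $-r^4$. So it is attained at a point $(y,t)$ with $|y-x|<r$, and then $t>t_1$. Since $\pl_t\varphi<0$, Definition~\ref{Def} excludes $y=x$. The ball $K_{|y-x|}(x)$ is disjoint from $A(t)$, and therefore
\[
-\frac{r^{3-s}}{2c_o}\ge\pl_t\varphi\ge-\gm|y-x|^{3-s}\ge-\gm r^{3-s}.
\]
This is false if $c_o$ is small.
\end{proof}

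\subsection{A contact lemma}
We shall use two choices of a weight $\eta$ and a local scale $r$:
\begin{align*}
&\text{(a)}\quad\eta(x)=\big(1-\tfrac14|x|^2\big)_+^2,&&r(x)=c_1\sqrt{\eta(x)},&&U=K_2;\\
&\text{(b)}\quad\eta(x)=(1+|x|^2)^{-\frac{N+s}2},&&r(x)=c_1,&&U=\rn .
\end{align*}
Fix $c_1\in(0,\frac12)$ in terms of the data so that, in both cases and for every $x\in U$, we have $K_{r(x)}(x)\subset U$ and
\begin{equation}\label{Eq:eta}
r(x)|\nabla\eta|+r(x)^2|D^2\eta|\le\tfrac12\delta\,\eta(x)\quad\text{in }K_{r(x)}(x).
\end{equation}
Note that $\eta\le c_1^{-2}r^2$. Put $\ell_o:=\delta c_1^2$.

\begin{lemma}\label{Lm:touch}
Let $A$ and $B$ be sub-solutions in $\Omega\times I$, and let $J\subset I$ be a compact interval. In case {\rm(a)} assume that $K_4\subset\Omega$ and that $A$ and $B$ are disjoint in $\overline K_3\times J$. In case {\rm(b)} assume that $\Omega=\rn$, that $A$ is bounded, and that $A$ and $B$ are disjoint. There exists $d>0$, depending only on $A$, $B$ and $J$, with the following property.

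Let $\ell\in C^\infty(J)$ satisfy $\ell\le\ell_o$ in $J$ and $\ell\le0$ at the end points. Suppose that
\begin{equation}\label{Eq:fail}
|x-y|<\ell(t)\eta(x)\quad\text{for some }t\in J,\ x\in A(t),\ y\in B(t).
\end{equation}
Then there exist $\kappa\in(0,1)$ and $(\bar x,\bar t)\in U\times J$, such that $\kappa\ell(\bar t)\eta(\bar x)\ge d$ and
\begin{equation}\label{Eq:touch}
\kappa\ell'(\bar t)\eta(\bar x)\ge2\Tail[A,B;1](\bar x,\bar t)-\gm\,\frac{\kappa\ell(\bar t)\eta(\bar x)}{r(\bar x)^{1+s}} .
\end{equation}
\end{lemma}

\begin{proof}
The set $S_A:=A\cap(\overline U\times J)$ is compact, the set $S_B:=B\cap(\rn\times J)$ is closed, and they are disjoint. Let $2d:=\min\{1,\dist(S_A,S_B)\}$. Define
\[
\kappa_n:=\inf\Big\{\frac{|x-y|+n(t-t')^2}{\ell(t)\eta(x)}:\ (x,t)\in S_A,\ (y,t')\in S_B,\ \ell(t)\eta(x)>0\Big\},
\]
and let $\kappa$ be the same infimum restricted to $t=t'$. By \eqref{Eq:fail}, $\kappa_n\le\kappa<1$. For $n\ge1/d$ the numerator is at least $d$. Hence the infimum is attained, at points $(x_n,t_n)$ and $(y_n,t_n')$ with $\ell(t_n)\eta(x_n)\ge d$ and
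\[
|x_n-y_n|+n(t_n-t_n')^2\le\ell_o .
\]
Along a subsequence these points converge to $(\bar x,\bar t)\in S_A$ and $(\bar y,\bar t)\in S_B$. The limit pair is admissible in the definition of $\kappa$. It follows that
\[
\kappa_n\to\kappa,\qquad n(t_n-t_n')^2\to0,\qquad|\bar x-\bar y|=\kappa\ell(\bar t)\eta(\bar x)\ge d .
\]
In particular $\bar x\in U$, $\bar y\in\Omega$, and $\bar t$ is interior to $J$.

Let $n$ be large, and set
\[
\rho(x):=\kappa_n\ell(t_n)\eta(x)-n(t_n-t_n')^2,\qquad\nu:=\frac{y_n-x_n}{|y_n-x_n|},\qquad\lambda:=|\nu+\nabla\rho(x_n)| .
\]
The function $\kappa_n\ell(t)\eta(x)-|x-y_n|-n(t-t_n')^2$ has a local maximum on $A$ at $(x_n,t_n)$. The function $-|x_n-y|-n(t_n-t')^2$ has a local maximum on $B$ at $(y_n,t_n')$. Their spatial gradients have lengths $\lambda$ and $1$. Adding the two inequalities of Definition~\ref{Def} gives
\[
\kappa_n\ell'(t_n)\eta(x_n)\ge\lambda H[A(t_n)](x_n)+H[B(t_n')](y_n).
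\]
For large $n$ we have $\rho(x_n)=|x_n-y_n|\ge\frac12\kappa_n\ell(t_n)\eta(x_n)$. Thus \eqref{Eq:eta} and the choice of $\ell_o$ give \eqref{Eq:rho} with radius $r(x_n)$. Condition \eqref{Eq:sep} for $A(t_n)$ and $B(t_n')$ follows from the definition of $\kappa_n$. By Proposition~\ref{Prop:contact},
\[
\kappa_n\ell'(t_n)\eta(x_n)\ge2\int_{\rn}(1-\chi_{A(t_n)}-\chi_{B(t_n')})\,k_{r(x_n)}(z-x_n)\dd z-\gm\frac{\kappa_n\ell(t_n)\eta(x_n)}{r(x_n)^{1+s}} .
\]
The functions $\chi_A$ and $\chi_B$ are upper semicontinuous, and the kernels converge in $L^1$. By Fatou's lemma we may pass to the limit. Finally, $k_{r(\bar x)}\ge k_1$, with equality outside $K_1$, and $A(\bar t)$ and $B(\bar t)$ are disjoint in $K_1(\bar x)$. So we may replace $k_{r(\bar x)}$ by $k_1$, and \eqref{Eq:touch} follows.
\end{proof}

\subsection{The tail of a translation}
When a solution is compared with its translate, the far part of the tail is of the order of the translation, whatever the solution looks like there.

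\begin{lemma}\label{Lm:far}
Let $(A,B)$ be a solution and $0<R\le\frac14D$. Let $0\le\zeta\le1$ be a Lipschitz function that equals $1$ in $K_{D/2}(x_o)$, vanishes outside $K_D(x_o)$, and satisfies $|\nabla\zeta|\le4/D$. Then for almost every $t$, all $x\in K_{D/4}(x_o)$ and all $\tau\in\rn$,
\[
\Tail[A,B+\tau;R](x,t)\ge\int_{\rn}(\chi_{A(t)+\tau}-\chi_{A(t)})\,k_R(z-x)\,\zeta(z)\dd z-\gm\frac{|\tau|}{D^{1+s}} .
\]
\end{lemma}

\begin{proof}
For almost every $t$ we have $|\Sigma(t)|=0$, and then $1-\chi_{B(t)+\tau}=\chi_{A(t)+\tau}$ a.e. Put $f:=k_R(\cdot-x)(1-\zeta)$. The part of the tail that has been left out is
\[
\int_{A(t)}\big(f(z+\tau)-f(z)\big)\dd z\ge-|\tau|\,\|\nabla f\|_{L^1}\ge-\gm|\tau|D^{-1-s}.\qedhere
\]
\end{proof}

\section{Geometric weak Harnack estimates}\label{S:Harnack}

\subsection{Proof of Theorem~\ref{Thm:WH}}
Assume $x_o=0$ and $R=1$. Then $S\le1$ and $g\le\int k_1\le\gm$. Let $t_1:=t_o-\frac12S$. As $A$ and $B$ are closed, they are disjoint in $\overline K_3\times J$, where $J=[t_1,t_2]\subset I$ for some $t_2\in(t_o,t_o+\frac12)$. Let $d$ be given by Lemma~\ref{Lm:touch} in case (a).

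By Fatou's lemma, the tail is lower semicontinuous in $(x,t)$, and it is continuous in $x$. Hence
\[
Z:=\Big\{t\in[t_1,t_o]:\ \min_{\overline K_2}\Tail[A,B;1](\cdot,t)\le\tfrac12g\Big\}
\]
is a compact null set. Let $c$ be small and $\Lambda$ large, both to be chosen. We can find a smooth $\psi\ge0$ on $J$ with
\[
\psi\ge\Lambda+cg\ \text{ on }Z\cup[t_o,t_2],\qquad\int_{t_1}^{t_o}\psi\dd t\le\tfrac14cgS,\qquad\int_{t_1}^{t_2}\psi\dd t\ge cg .
\]
Define the level
\[
\ell(t):=\int_{t_1}^t(cg-\psi)\dd t' .
\]
Then $\ell\le0$ at the end points, $\ell(t_o)\ge\frac14cgS$, and $\ell,\ell'\le cg$. In particular $\ell\le\ell_o$ if $c$ is small.

Suppose that \eqref{Eq:fail} holds. Since $\eta r^{-1-s}\le\gm$, Lemma~\ref{Lm:touch} gives
\[
\kappa\ell'(\bar t)\eta(\bar x)\ge2\Tail[A,B;1](\bar x,\bar t)-\gm cg,\qquad d\le\kappa\eta(\bar x)\le1 .
\]
If $\bar t\notin Z\cup[t_o,t_2]$, then $cg\ge g-\gm cg$. We exclude this by fixing $c$ small in terms of the data. If $\bar t\in Z\cup[t_o,t_2]$, then $-\Lambda d\ge-\gm$, which we exclude by taking $\Lambda$ large. Thus \eqref{Eq:fail} is false. For $x\in A(t_o)\cap K_1$ and $y\in B(t_o)$ we conclude that
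\[
|x-y|\ge\ell(t_o)\eta(x)\ge\tfrac18cgS .
\]
Neither $d$ nor $\Lambda$ appears in this bound.\qed

\subsection{Proof of Theorem~\ref{Thm:WH2}}
We use case (b) of Lemma~\ref{Lm:touch} on $J=[t_o-1,t_2]\subset I$, for some $t_2>t_o$. The function $g(t):=\int\chi_G(z,t)\eta(z)\dd z$ is bounded by $\gm$, and it is lower semicontinuous because $G$ is open. Since $k_1(z-x)\ge\eta(x)\eta(z)$, inequality \eqref{Eq:touch} implies
\begin{equation}\label{Eq:ode}
\kappa\,(\ell'+\gm_1\ell)(\bar t)\ge2g(\bar t)
\end{equation}
for some $\gm_1$ depending only on the data.

Take $\tilde g\in C_o^\infty(t_o-1,t_o)$ with $0\le\tilde g\le g$, and a smooth $\psi>0$ on $J$. Let $\ell$ solve
\[
\ell'+\gm_1\ell=c\tilde g-\psi,\qquad\ell(t_o-1)=0,
\]
where $c\in(0,1)$ is so small that $\ell\le c\int\tilde g\le\ell_o$. Choose $\psi$ so large near $t_2$ that $\ell(t_2)\le0$. For this $\ell$, inequality \eqref{Eq:ode} is impossible, and so \eqref{Eq:fail} is false. Hence for $x\in A(t_o)$,
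\[
\dist\big(x,B(t_o)\big)\ge\eta(x)\Big(ce^{-\gm_1}\int_{t_o-1}^{t_o}\tilde g\dd t-\int_{t_o-1}^{t_o}\psi\dd t\Big).
\]
The last integral can be made arbitrarily small. By lower semicontinuity, the integral of $\tilde g$ can be made arbitrarily close to that of $g$.\qed

\section{Interior gradient estimates}\label{S:grad}
We prove Theorem~\ref{Thm:grad}, assuming as we may that $M<\infty$. Take $x',y'\in K'_R$ with
\[
h:=u(x',t_o)-u(y',t_o)>0,
\]
and note that $h\le M$. The sub-solutions $A$ and $B+he_N$ are disjoint everywhere, and the gap between them is $\{u<z_N<u+h\}$.

Let $x_o:=(x',u(x',t_o))$. For $t\in(t_o-S,t_o]$, the part of the gap above $K'_R$ has volume $h|K'_R|$. It lies within distance $4R+2M$ of every point of $K_{2R}(x_o)$. Therefore
\[
\Tail[A,B+he_N;R]\ge\frac{c\,hR^{N-1}}{(R+M)^{N+s}}\quad\text{in }K_{2R}(x_o)\times(t_o-S,t_o].
\]
The point $(y',u(x',t_o))$ belongs to $B(t_o)+he_N$, and its distance from $x_o\in A(t_o)$ is $|x'-y'|$. By Theorem~\ref{Thm:WH},
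\[
|x'-y'|\ge c\,h\,\frac{S}{R^{1+s}}\Big(1+\frac MR\Big)^{-N-s},
\]
which is the asserted Lipschitz bound.\qed

\section{H\"older regularity of the gradient}\label{S:Holder}
In this section the constants $\gm$ and $c$ may also depend on $L$. The letters $x$ and $y$ denote points of $\rr^{N-1}$.

\subsection{The induction}
To prove Theorem~\ref{Thm:Lip}, we place the vertex at the origin and take $R=1$. We shall fix $r_o,\mu,\alpha\in(0,1)$, in this order, subject to
\begin{equation}\label{Eq:alpha}
\alpha\le\tfrac12s,\qquad\mu^\alpha\ge\tfrac12 .
\end{equation}
Set $r_j:=\mu^jr_o$ and $\omega_j:=\mu^{\alpha j}(2L+1)$. It suffices to show that for all $j\ge0$,
\begin{equation}\label{Eq:ind}
\essosc_{Q'_{r_j}}\pl_iu\le\omega_j,\qquad i=1,\dots,N-1 .
\end{equation}
This is clear for $j=0$. Assume it holds up to $j$, and rescale so that $r_j$ becomes $1$. Write $\omega:=\omega_j$ and $P:=1/r_j$. The rescaled solution is a graph in $K_P\times(-1,0]$. By \eqref{Eq:alpha} and \eqref{Eq:ind}, we have $P^{-s}\le\omega\le2L+1$, and there is $p\in\rr^{N-1}$ with $|p|\le\gm$ and
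\begin{equation}\label{Eq:growth}
|\nabla u(x,t)-p|\le\gm_1\omega\max\{1,|x|\}^{s/2}\quad\text{a.e. in }K'_P\times(-1,0].
\end{equation}
Here $\gm_1$ does not depend on $r_o$, $\mu$ or $\alpha$. As $u$ is continuous, such bounds hold on every time slice.

The origin lies in $A\cap B$. By Lemma~\ref{Lm:ball}, for each $t\in(-1,0]$ both $A(t)$ and $B(t)$ meet a fixed ball $K_{\gm}$, and hence so does $\Sigma(t)$. Consequently $|u|\le\gm$ in $Q'_1$. We fix $r_o$ so small that this argument applies, that $P\ge16$, and that the graph over $K'_1$ lies in $K_{P/16}$.

\subsection{Continuity in time}
We claim that
\begin{equation}\label{Eq:time}
|u(x_1,t_2)-u(x_1,t_1)|\le\gm\,\omega\,(t_2-t_1)^{1/2}\quad\text{for }x_1\in K'_{1/2},\ -1<t_1<t_2\le0 .
\end{equation}
Let $\beta:=\frac18(t_2-t_1)^{1/2}$, $\sigma>0$ and
\[
\psi(x,t):=p\cdot x+\frac{\gm_1\omega}{\beta}|x-x_1|^2+\frac{\Lambda\omega}{\beta}(t-t_1)+\frac{\sigma}{t_2-t}.
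\]
Let $(\bar x,\bar t)$ maximize $u-\psi$ over $\overline{K'}_{1/4}(x_1)\times[t_1,t_2)$. Comparing with $(x_1,\bar t)$ and using \eqref{Eq:growth}, we find $|\bar x-x_1|\le\beta\le\frac18$. So $q:=\nabla\psi(\bar x,\bar t)$ satisfies $|q-p|\le2\gm_1\omega$, and
\[
u(\bar x+y,\bar t)-u(\bar x,\bar t)-q\cdot y\le
\begin{cases}\gm_1\omega|y|^2/\beta&\text{if }|y|\le\frac18,\\ \gm\omega|y|^{1+s/2}&\text{if }\frac18<|y|\le\frac12P.\end{cases}
\]
The region at distance more than $\frac12P$ contributes at most $\gm P^{-s}$ to the curvature. Hence by \eqref{Eq:H},
\[
H[A(\bar t)]\big(\bar x,u(\bar x,\bar t)\big)\ge-\gm\omega/\beta-\gm P^{-s}\ge-\gm\omega/\beta .
\]
If $\bar t>t_1$, then Definition~\ref{Def} with $\varphi=x_N-\psi$ gives $-\Lambda\omega/\beta\ge-\gm\omega/\beta$. We fix $\Lambda$ so large that this is false. Then $\bar t=t_1$. Letting $\sigma\to0$, we obtain
\[
u(x_1,t_2)-u(x_1,t_1)\le\gm_1\omega\beta+\Lambda\omega(t_2-t_1)/\beta .
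\]
The same argument applied to $B$ gives the lower bound, and \eqref{Eq:time} follows.

\subsection{Reduction of oscillation}
Let $R\le\frac1{16}$ be a radius to be fixed. Take $\phi\in C_o^\infty(K'_R)$ with $\int\phi=1$, $0\le\phi\le\gm R^{1-N}$ and $\int|\nabla\phi|\le\gm/R$. Fix $i$. By \eqref{Eq:ind}, for one of the directions $e=\pm e_i$ and some $b\in\rr$, we have
\[
b-\omega\le\pl_eu\le b\ \text{ in }Q'_1,\qquad\int\phi\,\big(b-\pl_eu(\cdot,0)\big)\dd x\ge\tfrac12\omega .
\]
Integrating by parts and using \eqref{Eq:time}, we find $S=cR^2\le R^{1+s}$ such that
\begin{equation}\label{Eq:avg}
\int\phi\,\big(b-\pl_eu(\cdot,t)\big)\dd x\ge\tfrac14\omega\quad\text{for }-2S\le t\le0 .
\end{equation}
Choose $\mu\le R$ with $\mu^{1+s}\le S$. For small $h>0$ put
\[
\tau:=h(e,b+h)\in\rn,\qquad w(x,t):=u(x-he,t)+h(b+h)-u(x,t).
\]
In $K_{P/2}$, the sets $A+\tau$ and $B+\tau$ are the subgraph and the supergraph of $u+w$. We have $w\ge h^2$ in $K'_{3/4}$, so $A$ and $B+\tau$ are disjoint there. By \eqref{Eq:growth} and \eqref{Eq:avg}, for $h$ small and $-2S\le t\le0$,
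\[
w\ge-\gm h\omega|x|^{s/2}\ \text{ for }\tfrac34\le|x|\le\tfrac12P,\qquad\int\phi\,w\dd x\ge\tfrac14h\omega-O(h^2)\ge\tfrac15h\omega .
\]

Let $(x_o,t_o)\in Q'_\mu$ and $X_o:=(x_o,u(x_o,t_o))$. Take $X\in K_{2R}(X_o)$ and $t\in(t_o-S,t_o)$. By \eqref{Eq:time} and the Lipschitz bound, the part of the gap above $K'_R$ lies within distance $\gm R$ of $X$ when $h$ is small. We apply Lemma~\ref{Lm:far} with center $0$ and $D=\frac12P$, and integrate first in the vertical direction. For almost every such $t$,
\begin{align*}
\Tail[A,B+\tau;R](X,t)&\ge\frac{c}{R^{N+s}}\int_{K'_R}w\dd x-\gm h\omega\int_{|x|\ge3/4}|x|^{\frac s2-N-s}\dd x-\gm hP^{-1-s}\\
&\ge h\omega\,\big(cR^{-1-s}-\gm\big).
\end{align*}
We fix $R$ so small that the right-hand side is at least $h\omega$. This also fixes $S$ and $\mu$.

The point $X_o+w(x_o,t_o)e_N$ lies in $B(t_o)+\tau$. Theorem~\ref{Thm:WH} therefore gives
\[
w(x_o,t_o)\ge cS\,h\omega=:c_*h\omega\quad\text{for all }(x_o,t_o)\in Q'_\mu .
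\]
Dividing by $h$ and letting $h\to0$, we get $\pl_eu\le b-c_*\omega$ in $Q'_\mu$. So the oscillation of $\pl_iu$ in $Q'_\mu$ is at most $(1-c_*)\omega$. The numbers $\mu$ and $c_*$ do not depend on $j$ or $\alpha$. We finally choose $\alpha$ satisfying \eqref{Eq:alpha} and $\mu^\alpha\ge1-c_*$. Then \eqref{Eq:ind} holds for $j+1$, and Theorem~\ref{Thm:Lip} is proved.\qed

\subsection{Proof of Theorem~\ref{Thm:Liouville}}
Apply Theorem~\ref{Thm:grad} with $S=R^{1+s}$ and let $R\to\infty$. This bounds $|\nabla u|$ everywhere in terms of the data and $C$. Then Theorem~\ref{Thm:Lip}, again with $R\to\infty$, shows that $\nabla u$ is a constant $p$. Thus $u=p\cdot x+b(t)$. Half-spaces have zero curvature, so Definition~\ref{Def} says that $b'=0$ in the viscosity sense. Hence $b$ is constant.\qed

\section{Regularity of flat solutions}\label{S:flat}
We prove Theorem~\ref{Thm:flat} with $R=1$. A vector $\tau\in\rn$ is called \emph{admissible} in $Q_r$ if
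\[
A\cap(B+\tau)\cap Q_r=\emptyset .
\]
In this case $\chi_{A+\tau}\ge\chi_A$ in $Q_r$, because $A\cup B$ is the whole space. Let $\Gamma_\theta:=\{\tau:\tau_N\ge\theta|\tau|\}$. We consider the property
\begin{equation}\label{Eq:mono}
\text{every }\tau\in\Gamma_\theta\text{ with }h\le|\tau|\le\tfrac18\text{ is admissible in }Q_r .
\end{equation}
If $x\in A(t)\cap K_{7/8}$, $|\tau|\le\frac18$ and $x-\tau\in B(t)$, then flatness gives $\tau_N\le2\varepsilon$. Hence \eqref{Eq:mono} holds with $\theta=\frac14$, $h=9\varepsilon$ and $r=\frac78$.

\subsection{Improvement of monotonicity}
The next lemma halves the length of admissible translations, at a small cost in the opening of the cone and in the size of the cylinder.

\begin{lemma}\label{Lm:improve}
There exists $\gm_o>1$ depending only on the data, such that the following holds. Let $\frac14\le\theta<\theta+\sigma\le\frac12$ and $\frac34\le r\le\frac78$, and suppose $\gm_oh\sigma^{-3}\le\frac18$. If \eqref{Eq:mono} holds for $(\theta,h,r)$, then it holds for $(\theta+\sigma,\frac12h,r-\gm_oh\sigma^{-3})$.
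\end{lemma}

\begin{proof}
Let $\Lambda\ge24$ be a constant to be fixed in terms of the data, and set
\[
R:=\Lambda h/\sigma,\qquad D:=\Lambda R/\sigma .
\]
We shall have $\gm_o\ge\Lambda^2$, so that $4h\le R$ and $24R\le D\le\frac18$. Fix a unit vector $e\in\Gamma_{\theta+\sigma}$. We prove the following claim, with some $c_*\in(0,1)$ depending only on the data.

\smallskip
\emph{Claim.} If $a\in[\frac12h,h]$, $D<r'\le r$, and $ae$ is admissible in $Q_{r'}$, then $a'e$ is admissible in $Q_{r'-D}$ for every $a'\in[a-c_*\sigma h,a]$.
\smallskip

Starting from $a=h$, at most $1/(c_*\sigma)$ applications of the claim cover all $a'\in[\frac12h,h]$. The total loss in the radius is at most $\Lambda^2c_*^{-1}h\sigma^{-3}$. So the lemma follows with $\gm_o=\Lambda^2/c_*$.

Suppose that the claim fails. Then there is $(x_o,t_o)\in A\cap Q_{r'-D}$ with $x_o-a'e\in B(t_o)$. Note that $Q_D(x_o,t_o)\subset Q_{r'}$. To simplify the notation, we move $x_o$ to the origin. Both $A(t_o)$ and $B(t_o)$ meet $K_{R/2}$. By Lemma~\ref{Lm:ball}, for each $t\in(t_o-c_oR^{1+s},t_o]$ there are points
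\[
x_A\in A(t)\cap K_R,\qquad x_B\in B(t)\cap K_R .
\]
Fix such a time $t$. If $z\in K'_R\times[-6R,-4R]$, then $x_A-z$ lies in $\Gamma_{1/2}$ and has length between $3R$ and $8R$. By \eqref{Eq:mono}, $z\notin B(t)$. In the same way, $z-x_B$ is admissible if $z\in K'_R\times[4R,6R]$, and then $z\notin A(t)$. Thus
\begin{equation}\label{Eq:topbottom}
K'_R\times[-6R,-4R]\subset A(t),\qquad\big(K'_R\times[4R,6R]\big)\cap A(t)=\emptyset .
\end{equation}

Take $\phi\in C_o^\infty(K_{12R})$ with $0\le\phi\le1$, $\phi=1$ in $K_{6R}$, and $|D^2\phi|\le\gm R^{-2}$. Define
\[
F(\tau):=\int_{\rn}(\chi_{A(t)+\tau}-\chi_{A(t)})\,\phi\dd z,\qquad\mathbf n:=\int_{A(t)}\nabla\phi\dd z .
\]
Since $F(\tau)=\int_{A(t)}(\phi(z+\tau)-\phi(z))\dd z$, Taylor's formula gives
\begin{equation}\label{Eq:linear}
|F(\tau)-\tau\cdot\mathbf n|\le\gm|\tau|^2R^{N-2}\quad\text{for }|\tau|\le R .
\end{equation}
The vector $he_N$ is admissible, so the integrand of $F(he_N)$ is non-negative. Restricting the integral to $K'_R\times(-5R,5R)$ and using \eqref{Eq:topbottom}, we get $F(he_N)\ge h|K'_R|$. Next, $e^*:=e-\sigma e_N$ satisfies $\frac12\le|e^*|\le1$ and lies in $\Gamma_\theta$. So $2he^*$ is admissible and $F(2he^*)\ge0$. By \eqref{Eq:linear},
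\[
e_N\cdot\mathbf n\ge|K'_R|-\gm hR^{N-2},\qquad e^*\cdot\mathbf n\ge-\gm hR^{N-2}.
\]
We use \eqref{Eq:linear} once more, with $e=e^*+\sigma e_N$ and $h=\sigma R/\Lambda$. For $\Lambda$ large this gives
\[
F(ae)\ge a\big(\sigma|K'_R|-\gm hR^{N-2}\big)\ge c\,\sigma hR^{N-1}.
\]

Now apply Lemma~\ref{Lm:far} with $\tau=ae$. By the hypothesis of the claim, the integrand there is non-negative. Moreover $k_R(z-x)\zeta(z)\ge(14R)^{-N-s}\phi(z)$ for $x\in K_{2R}$. Hence, for such $x$ and almost every $t\in(t_o-c_oR^{1+s},t_o)$,
\[
\Tail[A,B+ae;R](x,t)\ge\frac{c\,\sigma h}{R^{1+s}}-\frac{\gm h}{D^{1+s}}\ge\Big(c-\frac{\gm}{\Lambda}\Big)\frac{\sigma h}{R^{1+s}} .
\]
We fix $\Lambda$ so large that also $\gm/\Lambda\le\frac12c$. Theorem~\ref{Thm:WH}, with $S=c_oR^{1+s}$, yields
\[
\dist\big(x_o,B(t_o)+ae\big)\ge2c_*\sigma h
\]
for some $c_*$ depending only on the data. On the other hand, $x_o+(a-a')e$ belongs to $B(t_o)+ae$, and $a-a'\le c_*\sigma h$. This contradiction proves the claim.
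\end{proof}

\subsection{Proof of Theorem~\ref{Thm:flat}}
For $j\ge0$ let
\[
h_j:=9\varepsilon\,2^{-j},\qquad\sigma_j:=2^{-5-j/4}.
\]
Then $\sum_j\sigma_j<\frac14$ and $\sum_j\gm_oh_j\sigma_j^{-3}\le\gm\varepsilon$. We fix $\varepsilon\le\frac1{64}$ so that the last sum is at most $\frac18$. Lemma~\ref{Lm:improve} can then be iterated indefinitely, starting from $(\frac14,h_0,\frac78)$. It follows that every $\tau\in\Gamma_{1/2}$ with $0<|\tau|\le\frac18$ is admissible in $Q_{3/4}$. For longer translations we use the flatness directly. Altogether,
\begin{equation}\label{Eq:cone}
x_N-y_N\le\tfrac12|x-y|\quad\text{whenever }(x,t)\in A\cap Q_{3/4}\text{ and }(y,t)\in B\cap Q_{3/4}.
\end{equation}

Let $(x',t)\in Q'_{5/8}$. The segment $\{x'\}\times[-2\varepsilon,2\varepsilon]$ lies in $K_{3/4}$ and joins a point of $A(t)$ to a point of $B(t)$. It therefore contains a point $(x',u(x',t))\in\Sigma(t)$, and $|u|\le\varepsilon$. By \eqref{Eq:cone}, no point of $A(t)\cap K_{3/4}$ lies vertically above this point, and no point of $B(t)\cap K_{3/4}$ lies vertically below it. So $A$ and $B$ are the subgraph and the supergraph of $u$ in $Q_{3/4}\cap\{|x'|<\frac58\}$.

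The function $u$ is bounded and has a closed graph, hence it is continuous. By \eqref{Eq:cone} again, $|\nabla u|\le1/\sqrt3$. The oscillation estimate now follows from Theorem~\ref{Thm:Lip} with $L=1$, applied in the cylinder of radius $\frac18$ with vertex $(x',u(x',t),t)$ for each $(x',t)\in Q'_{1/2}$.\qed

\end{document}
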